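\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\title{Vectors with Lifetimes and the Steinitz Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be the unit ball of a norm on $\R^d$. Each of finitely many
vectors of $B$ is alive during some interval of time, and at most $N$ are
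alive at once. Let $\delta_N(B)$ be the least number such that the vectors
can always be given permanent signs for which, at every moment, the signed
sum of the living vectors has norm at most $\delta_N(B)$.

We determine $\delta_N(B)$ up to absolute constant factors for all $N$ and
all norms of dimension at least two. It has the order of $M_N(B)$, the
largest expected norm of a dyadic martingale with $N$ steps in $B$, and
also the order of the value of the $N$-round online balancing game. The
total number of vectors plays no role. For example, $\delta_N$ is of order
$\sqrt N$ for the Euclidean ball and of order $\min(N,\sqrt{N\log d})$ for
the cube.

As an application, we show that for every norm the factor $d$ in the
Steinitz lemma can be replaced by $O(M_N(B))$ with
$N=\lceil d\log 2d\rceil$. This is $O(\sqrt{d\log d})$ for all $2$-smooth
norms and $O(\sqrt d\log d)$ for all polytopes with polynomially many
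facets.
\end{abstract}

\section{Introduction}

Let $B\subset\R^d$ be the unit ball of a norm $\|\cdot\|$. We are given
vectors $v_1,\ldots,v_n\in B$ and intervals $I_i=[\alpha_i,\beta_i)$, their
\emph{lifetimes}. We assume that no point lies in more than $N$ of the
$I_i$, while $n$ is arbitrary. We look for signs $\eps_i\in\{-1,1\}$ for
which
$$
\max_{t\in\R}\ \Bigl\|\sum_{i:\,t\in I_i}\eps_iv_i\Bigr\|
$$
is as small as possible. Let $\delta_N(B)$ be the supremum of the optimum
over all such inputs. Trivially $\delta_N(B)\le N$.

To get a feeling for the problem, let $B$ be the Euclidean ball, and suppose
that any two lifetimes are nested or disjoint. We treat the vectors from the
longest lifetime to the shortest. When $v_i$ comes up, the sum of the vectors
signed so far is a constant vector $y$ on $I_i$, and one of the two signs
gives $\|y\pm v_i\|^2\le\|y\|^2+1$. So we achieve $\sqrt N$. If lifetimes
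cross, then $y$ varies along $I_i$, and different moments ask for different
signs. Random signs are no substitute, since they lose a factor that grows
with~$n$.

The greedy rule is a strategy in the classical \emph{online balancing game}
\cite{Spe77}. In each of $N$ rounds Pusher presents a vector of $B$ and
Chooser signs it, and Chooser pays the norm of the final sum. Let $V_N(B)$ be
the value of this game. Let
$$
M_N(B):=\sup\ \Ex\,\Bigl\|\sum_{k=1}^N\eps_ku_k\Bigr\|,
$$
where the $\eps_k$ are independent uniform signs and $u_k\in B$ is an
arbitrary function of $\eps_1,\ldots,\eps_{k-1}$. Clearly $M_N$ is
nondecreasing in $N$, and $M_{kN}\le kM_N$. Our main result says that
crossing lifetimes cost only a constant factor, in every norm.

\begin{theorem}\label{t:ub}
There is an absolute constant $C$ such that $\delta_N(B)\le C\,M_N(B)$ for
all $d$, $B$, and~$N$.
\end{theorem}

The proof, in Section~\ref{s:ub}, relaxes the problem to a convex game and
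lets an optimal adversary supply the scale on which time is measured.
In Section~\ref{s:lb} we show that the bound is tight for each individual
norm.

\begin{theorem}\label{t:lb}
If $d\ge2$, then $\delta_N(B)\ge V_N(B)\ge M_N(B)/29$ for all $B$ and $N$.
\end{theorem}

The quantity $M_N(B)$ is usually easy to estimate. A norm is
\emph{$2$-smooth with constant $\kappa$} if
$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+2\kappa^2\|y\|^2$ for all $x,y$, and then
$M_N\le\kappa\sqrt N$. For $2\le p<\infty$ we can take $\kappa=\sqrt{p-1}$ in
$\ell_p$, in the Schatten class $S_p$ \cite{BCL}, and in their subspaces and
quotients. If $B$ is a polytope with $m$ facets, then
$M_N\le\sqrt{2N\ln m}$, by the usual exponential moment bound. For the cube
$[-1,1]^d$, $d\ge2$, this gives the right order $\min(N,\sqrt{N\log d})$,
since $\ell_\infty^d$ contains $\ell_1^k$ for $k=\lfloor\log_2d\rfloor$.

\heading{The Steinitz lemma. }
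The \emph{Steinitz constant} $S(B)$ is the least number such that every
finite family of vectors of $B$ with zero sum can be ordered with all partial
sums of norm at most $S(B)$. Grinberg and Sevastyanov \cite{GS} proved
$S(B)\le d$. This has the right order for the $\ell_1$ norm, and it is an old
problem to find out for which norms one can do better; see \cite{Bar}. In
Section~\ref{s:st} we reduce this problem to the one with lifetimes.

\begin{theorem}\label{t:st}
There is an absolute constant $C$ such that
$S(B)\le C\,M_{\lceil d\log 2d\rceil}(B)$ for every norm on~$\R^d$.
\end{theorem}

\begin{corol}\label{c:st}
We have $S(B)=O(\kappa\sqrt{d\log2d})$ if the norm is $2$-smooth with
constant $\kappa$, and $S(B)=O(\sqrt{d\log 2d\,\log m})$ if $B$ has $m$
facets. For every uniformly smooth Banach space there is an $\eta>0$ such
that all of its $d$-dimensional subspaces have Steinitz constant
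$O(d^{1-\eta})$.
\end{corol}

The last statement uses Pisier's theorem \cite{Pis} that such a space has
martingale type $p$ for some $p>1$, so that $M_N=O(N^{1/p})$.

\heading{Earlier work. }
Banaszczyk \cite{Ban12} found orderings of $n$ vectors with partial sums
$O(\sqrt d+\sqrt{\log n})$ for the Euclidean ball and $O(\sqrt{d\log n})$ for
the cube; see \cite{DJJ} for algorithmic versions. A recent preprint of
OpenAI \cite{OAI} removes the dependence on $n$ in the Euclidean case and
proves $S(B)=O(\sqrt d)$ there. For that norm, Theorem~\ref{t:st} is weaker by
a factor of $\sqrt{\log d}$. Our proofs do not use these results.

Nested lifetimes correspond to balancing along the root-to-leaf paths of a
tree. This was studied in \cite{BJMSS,KRR}, with bounds that depend on the
size of the tree. Vectors that arrive and depart were studied by Gupta et
al.~\cite{GGKKS} in an online model where signs may be revised; we know the
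input in advance but never change a sign. The link between online games and
martingales is well established in learning theory \cite{ST,RS}.

\heading{The IP connection. }
Our starting point was the paper of Buchin, Matou\v{s}ek, Moser, and
P\'alv\"olgyi \cite{BMMP}. They used the Steinitz lemma to bound the length
$\tau(d)$ of minimal sequences with sum in the cube, a quantity arising in
integer programming, and they pointed out that a better Steinitz constant for
the cube would give their conjectured $\tau(d)=d^{d/2+o(d)}$. The bound
$O(\sqrt d\log d)$ of Corollary~\ref{c:st} suffices for this. We do not claim
that consequence as new, since it also follows from \cite{OAI} by a volume
argument like the one in \cite{KOW}.

Theorem~\ref{t:ub} has a direct meaning for integer programs. Suppose that
job $i$, if accepted, uses $v_i\in[-1,1]^d$ units of $d$ resources throughout
$I_i$. By the rounding argument of \cite{LSV}, every fractional selection of
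jobs can be made integral while each load, at each time, changes by only
$O(\sqrt{N\log2d})$. This is independent of the number of jobs and of the
length of the planning horizon.

\section{The Upper Bound}\label{s:ub}

We write $M:=M_N(B)$ and $\theta:=M/N$. The dual norm is $\|\cdot\|_*$. All
implicit constants are absolute. We number the vectors so that
$\alpha_1\le\cdots\le\alpha_n$.

\subsection{Two Lemmas}

A \emph{strategy} is a sequence of functions
$c_i\colon\{-1,1\}^{i-1}\to[-2,2]$, $i=1,\ldots,n$. Its \emph{outcome} on
$z\in\{-1,1\}^n$ is the vector $x\in\R^n$ with
$$
x_i=z_i+c_i(z_1,\ldots,z_{i-1}).
$$
The elimination step in the next lemma is of the kind introduced by
Banaszczyk \cite{Ban98}, and used by Guo, Fang, and Lu \cite{GFL} in their
proof of the Koml\'os conjecture.

\begin{lemma}\label{l:game}
If a convex set $K\subseteq\R^n$ contains all outcomes of some strategy, then
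it contains a point of $\{-1,1\}^n$.
\end{lemma}

\heading{Proof. }
We use induction on $n$, the case $n=0$ being trivial. Let $K'$ consist of
the $x'\in\R^{n-1}$ such that both $(x',c-1)$ and $(x',c+1)$ lie in $K$ for
some $c\in[-2,2]$. This set is convex and contains all outcomes of
$c_1,\ldots,c_{n-1}$. So it contains a sign vector. The corresponding
interval $[c-1,c+1]$ contains $1$ or $-1$.
\proofend

The second lemma is a finite version of Pisier's renorming argument
\cite{Pis}. It says that a bounded martingale in the dual space has small
quadratic variation, apart from an allowance of $4\theta^2$ per step.

\begin{lemma}\label{l:omega}
There is a convex function $\Omega$ from the dual unit ball to $[-M,0]$ such
that every random functional $X$ with $\|X\|_*\le\frac12$ satisfies
$$
\Ex\|X-\Ex X\|_*^2\le8\theta\bigl(\Ex\,\Omega(X)-\Omega(\Ex X)\bigr)+4\theta^2.
$$
\end{lemma}

\heading{Proof. }
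Let
$$
F(y):=\sup\ \Bigl(\Ex\Bigl\|y+\sum_{k\le\sigma}\eps_ku_k\Bigr\|
-\theta\,\Ex\sigma\Bigr),
$$
where $u_k\in B$ depends on $\eps_1,\ldots,\eps_{k-1}$ and $\sigma\ge0$ is a
bounded stopping time. Cutting the sum into blocks of $N$ terms, we see that
its expected norm is at most
$M\sum_{j\ge0}\Prob(\sigma>jN)\le M+\theta\,\Ex\sigma$. Hence
$\|y\|\le F(y)\le\|y\|+M$. Prescribing the first step gives
$$
F(y+u)+F(y-u)\le2F(y)+2\theta\qquad(u\in B).
$$
We set $\Omega(\varphi):=\sup_y(\ip\varphi y-F(y))$. This is convex and lies
in $[-M,0]$ for $\|\varphi\|_*\le1$.

Let $\psi:=\Ex X$. Since $\|\psi\|_*<1$, the supremum defining $\Omega(\psi)$
is attained at some $y$. For $u\in B$, the sequence
$g(k):=F(y+ku)-F(y)-k\ip\psi u$, $k\in\Z$, is nonnegative, vanishes at $0$,
and has second differences at most $2\theta$. So $g(k)\le\theta k(k+1)$ for
$k\ge0$. Given $\varphi$, write $\|\varphi-\psi\|_*=2\theta s$, choose
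$u\in B$ with $\ip{\varphi-\psi}u=2\theta s$, and let $k:=\lfloor s\rfloor$.
Testing $\Omega(\varphi)$ at $y+ku$, we get
$$
\Omega(\varphi)-\Omega(\psi)-\ip{\varphi-\psi}y
\ge2\theta sk-\theta k(k+1)\ge\theta(s^2-s)\ge\tfrac12\theta(s^2-1).
$$
It remains to put $\varphi=X$ and take expectations.
\proofend

\subsection{The Adversary's Clock}

By Lemma~\ref{l:game}, it is enough to find a strategy all of whose outcomes
satisfy $\|\sum_{i:\,t\in I_i}x_iv_i\|=O(M)$ for all $t$. Only finitely many
$t$ matter. The strategies form a compact convex set, and the outcome depends
affinely on the strategy. By the minimax theorem, Theorem~\ref{t:ub} thus
reduces to the following.

\begin{prop}\label{p:dual}
Let $(z,T,\varphi)$ have an arbitrary joint distribution, where
$z\in\{-1,1\}^n$, the time $T$ takes finitely many values, and
$\|\varphi\|_*\le\frac12$. Then some strategy satisfies
\begin{equation}\label{e:goal}
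\sum_{i=1}^n\Ex\bigl[x_i\ip\varphi{v_i};I_i\bigr]\le O(M).
\end{equation}
\end{prop}

Here and below $\Ex[X;J]$ stands for $\Ex[X\cdot 1_{T\in J}]$. Conditional
expectations given null events are taken to be zero.

First we change the time scale. We replace the values of $T$, in their order,
by consecutive intervals whose lengths are their probabilities, and we choose
a uniform point in the appropriate interval. Now $T$ is uniform on $[0,1)$.
The $I_i=[\alpha_i,\beta_i)$ become subintervals of $[0,1)$, still sorted by
their left endpoints, and
$$
\sum_i|I_i|\le N.
$$
This is the only use of the assumption on overlaps. Empty $I_i$ contribute
nothing to (\ref{e:goal}), and we set $c_i=0$ for them.

\heading{Windows and pieces. }
We use the standard pair of shifted dyadic grids. For
$\gamma\in\{0,\frac13\}$, the \emph{cells} of generation $j\in\Z$ are the
intervals $2^{-j}([0,1)+k+(-1)^j\gamma)$, $k\in\Z$. In either grid, every cell
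is the union of two cells of the next generation. Given a nonempty $I_i$,
choose $j$ with $3|I_i|<2^{-j}\le6|I_i|$. The endpoints of generation $j$ in
the two grids together are at least $2^{-j}/3$ apart. So in one of the grids,
a cell $W_i$ of generation $j$ contains the closure of $I_i$ in its interior.
We call $W_i$ the \emph{window} of~$i$.

The $i$th term of (\ref{e:goal}) involves only $c_i$, so the two grids can be
treated separately. We fix one of them, and from now on sums over $i$ are over
the indices whose windows belong to it.

The maximal cells contained in $I_i$ are the \emph{pieces} of $I_i$. They
partition $I_i$ up to a null set. Let $\PP_l(i)$, $l\ge1$, be the set of
pieces of length $2^{-l}|W_i|$. It has at most two members, and therefore
\begin{equation}\label{e:len}
\sum_i|W_i|\le6N,\qquad\sum_i\sum_{J\in\PP_l(i)}|J|\le12\cdot2^{-l}N.
\end{equation}

\heading{A martingale. }
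For a cell $J$, let $k(J)$ be the number of all $i\in\{1,\ldots,n\}$ with
$\alpha_i\le\inf J$. Then
\begin{equation}\label{e:order}
k(W_i)<i\le k(J)\qquad\mbox{for every piece $J$ of $I_i$.}
\end{equation}
We define the following functions of $z$:
$$
\mu_k(J):=\Ex[\varphi\mid z_1,\ldots,z_k,\ T\in J],\qquad
b_i(J):=\Ex[z_i\mid z_1,\ldots,z_{i-1},\ T\in J].
$$
Let $m_j:=\mu_{k(J)}(J)$, where $J$ is the cell of generation $j$ containing
$T$. When we pass to a subcell, $k(J)$ does not decrease. So $(m_j)$ is a
martingale.

Whenever a window $W$ is in view, $j$ denotes its generation, and we write
$$
f_l:=\|m_{j+l}-m_j\|_*.
$$

\begin{lemma}\label{l:var}
For every $l\ge1$, both of the sums
$$
\sum_W\Ex[f_l^2;W]\qquad\mbox{and}\qquad
\sum_i\sum_{J\in\PP_l(i)}\Ex\bigl[\|\mu_i(J)-\mu_{i-1}(J)\|_*^2;J\bigr]
$$
are at most $32\,lM^2/N$. The first sum is over the distinct windows.
\end{lemma}

\heading{Proof. }
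For a cell $W$ of generation $j$, let
$\Delta(W):=\Ex[\Omega(m_{j+l})-\Omega(m_j);W]\ge0$. The sequence
$\Ex\,\Omega(m_j)$ is nondecreasing and lies in $[-M,0]$, so the $\Delta(W)$
add up to at most $lM$. By Lemma~\ref{l:omega}, applied conditionally, and by
(\ref{e:len}), the first sum is at most
$8\theta lM+24\theta^2N\le32\,lM^2/N$.

For the second sum, fix a window $W$ and a subcell $J$ of length $2^{-l}|W|$.
The quantities $\Ex[\Omega(\mu_i(J))-\Omega(\mu_{i-1}(J));J]$ are nonnegative
for all $i$. By (\ref{e:order}), those with $W_i=W$ and $J\in\PP_l(i)$ add up
to at most
$$
\Ex\bigl[\Omega(\mu_{k(J)}(J))-\Omega(\mu_{k(W)}(J));J\bigr].
$$
By Jensen's inequality, the sum of this over all subcells $J$ of this length
is at most $\Delta(W)$. Lemma~\ref{l:omega} and (\ref{e:len}) now give the
same bound as before.
\proofend

\subsection{The Strategy}

\heading{Proof of Proposition~\ref{p:dual}. }
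For a window $W$, let $\Prob'$ and $\Ex'$ denote conditioning on $T\in W$ and
on $z_1,\ldots,z_{k(W)}$. Under $\Prob'$, the functional $m_j=\mu_{k(W)}(W)$
is constant. For $i$ with $W_i=W$ we set
$$
a_i:=\ip{\mu_{k(W)}(W)}{v_i},\qquad p_i:=\Prob'(T\in I_i),\qquad
\nu_i:=\sum_l\sum_{J\in\PP_l(i)}\Ex'[f_l;J].
$$
These are functions of $z_1,\ldots,z_{k(W)}$. We call $i$ \emph{heavy} if
$|a_i|p_i>3\nu_i$, and \emph{light} otherwise. We define
$$
c_i:=\begin{cases}-2\sgn a_i&\mbox{if $i$ is heavy,}\\
-b_i(W)&\mbox{if $i$ is light.}\end{cases}
$$
By (\ref{e:order}), this is a strategy.

If $i$ is heavy, then $x_ia_i\le-|a_i|$ and $|x_i|\le3$. On a piece
$J\in\PP_l(i)$ we may replace $\varphi$ by $m_{j+l}$, because $i\le k(J)$.
Hence
$$
\Ex'\bigl[x_i\ip\varphi{v_i};I_i\bigr]\le-|a_i|p_i+3\nu_i<0,
$$
and the heavy indices can be disregarded.

If $i$ is light, then $x_i=z_i-b_i(W)$ and $|x_i|\le2$. On a piece $J$ we may
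replace $\varphi$ by
$$
\mu_i(J)=\bigl(\mu_i(J)-\mu_{i-1}(J)\bigr)+\bigl(\mu_{i-1}(J)-m_j\bigr)+m_j.
$$
We show that each of the three terms contributes $O(M)$ to (\ref{e:goal}).

\heading{The first term. }
By the Cauchy--Schwarz inequality, (\ref{e:len}), and Lemma~\ref{l:var}, the
pieces with a given $l$ contribute at most
$$
2\sqrt{12\cdot2^{-l}N}\cdot\sqrt{32\,lM^2/N}=O\bigl(\sqrt l\,2^{-l/2}M\bigr).
$$
The sum over $l$ is $O(M)$.

\heading{The second term. }
Fix a window $W$ and a subcell $J$ of length $2^{-l}|W|$ that is a piece for
$n_{W,J}\ge1$ indices with window $W$. Averaging over $z_i$, we bound the
contribution of each of them by
$$
\Ex\bigl[\,|b_i(J)-b_i(W)|\cdot\|\mu_{i-1}(J)-m_j\|_*;J\bigr].
$$
The law of $z$ given $T\in J$ has density at most
$\Prob(T\in W)/\Prob(T\in J)\le2^l$ with respect to its law given $T\in W$.
So the relative entropy of these laws is at most $l$. The chain rule for
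relative entropy and Pinsker's inequality yield
$$
\sum_i\Ex\bigl[(b_i(J)-b_i(W))^2;J\bigr]\le2l\,|J|.
$$
Since $k(W)\le i-1\le k(J)$, Jensen's inequality gives
$\Ex[\|\mu_{i-1}(J)-m_j\|_*^2;J]\le\Ex[f_l^2;J]$. So the pair $(W,J)$
contributes at most $(2l\,|J|\,n_{W,J})^{1/2}\,\Ex[f_l^2;J]^{1/2}$. Using
Cauchy--Schwarz once more, we find that all pairs with a given $l$ contribute
at most
$$
\sqrt{24\,l\,2^{-l}N}\cdot\sqrt{32\,lM^2/N}=O\bigl(l\,2^{-l/2}M\bigr).
$$
Again the sum over $l$ is $O(M)$.

\heading{The third term. }
This is where lightness is needed. We fix a window $W$ and work under
$\Prob'$. We have to bound
$$
L:=\Ex'\sum_{i:\,T\in I_i}a_ix_i,
$$
where the sum is restricted to the light indices with window $W$. Under
$\Prob'$ this set of indices and the $a_i$ are fixed, and the $x_i$ are
martingale differences. Indices with $p_i=0$ can be omitted.

Each of the $I_i$ contains one of the five points that divide $W$ into six
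equal parts. We sort the indices into classes according to such a point and
to the integer $s\ge0$ with $2^{-s-1}<p_i\le2^{-s}$. Let $A$ be a class, and
let
$$
Z:=\max_t\Bigl|\sum_{i\in A:\,t\in I_i}a_ix_i\Bigr|.
$$
Since $Z^4$ is a convex function of the $x_i$, its expectation can only grow
if we replace the $x_i$, from the last to the first, by independent uniform
signs times $2$. The intervals of $A$ have a common point, so the sets
$\{i\in A:t\in I_i\}$ form two chains under inclusion. The inequalities of
Doob and Khintchine therefore give
$(\Ex'Z^4)^{1/4}=O\bigl((\sum_{i\in A}a_i^2)^{1/2}\bigr)$. The union of the
intervals of $A$ is covered by two of them, so it contains $T$ with
probability at most $2^{1-s}$. By H\"older's inequality, $A$ contributes to
$L$ at most
\begin{equation}\label{e:class}
O(2^{-3s/4})\Bigl(\sum_{i\in A}a_i^2\Bigr)^{1/2}.
\end{equation}

Let $\rho_{il}$ be the $\Prob'$-probability that $T$ lies in a member of
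$\PP_l(i)$. For $i\in A$ we have $\rho_{il}\le2^{-s}$, and so
$$
|a_i|\le\frac{3\nu_i}{p_i}
\le6\cdot2^s\sum_l\rho_{il}^{1/2}(\Ex'f_l^2)^{1/2}
\le6\cdot2^{5s/8}\sum_l\rho_{il}^{1/8}(\Ex'f_l^2)^{1/2}.
$$
We substitute this into (\ref{e:class}) and use the triangle inequality in
$\ell_2$. The resulting factors $2^{-s/8}$ are summable over the classes, and
we obtain
$$
L\le O(1)\sum_l(\Ex'f_l^2)^{1/2}
\Bigl(\sum_{i:\,W_i=W}\rho_{il}^{1/4}\Bigr)^{1/2}.
$$

The third term contributes $\sum_W\Ex[L;W]$ in total. We have
$\Ex[\rho_{il};W_i]\le2^{1-l}|W_i|$, and so
$\Ex[\rho_{il}^{1/4};W_i]\le2^{(1-l)/4}|W_i|$ by H\"older's inequality.
Cauchy--Schwarz, Lemma~\ref{l:var}, and (\ref{e:len}) bound the total by
$$
O(1)\sum_l\sqrt{lM^2/N}\cdot\sqrt{2^{-l/4}N}=O(M).
$$
This proves Proposition~\ref{p:dual}, and with it Theorem~\ref{t:ub}.
\proofend

\section{The Lower Bound}\label{s:lb}

\heading{Proof of Theorem~\ref{t:lb}. }
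The inequality $\delta_N\ge V_N$ is the usual tree construction; compare
\cite{BJMSS}. A strategy of Pusher assigns a vector to each sequence of fewer
than $N$ answers. These sequences correspond to the dyadic subintervals of
$[0,1)$ of the first $N$ generations, and we take those as lifetimes. Every
signing determines a play of Chooser, and the vectors of that play are exactly
those alive at a certain moment.

Next, a two-dimensional subspace carries a Euclidean norm with
$\|x\|\le|x|\le\sqrt2\,\|x\|$, by John's theorem. By always presenting a
Euclidean unit vector orthogonal to the current sum, Pusher shows that
$V_N\ge\sqrt{N/2}$.

Now fix a strategy of Chooser that guarantees a payment of at most $V$. It
also guarantees this after fewer than $N$ rounds, since Pusher may continue
with zero vectors. Let $Y=\sum_k\eps_ku_k$ be as in the definition of $M_N$.
Choose $\varphi$, depending on the signs, with $\|\varphi\|_*\le1$ and
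$\ip\varphi Y=\|Y\|$. Fix $w\in B$ and $\psi$ with $\|\psi\|_*=\ip\psi w=1$,
and set
$$
\Phi_k:=\Ex[\varphi+2\psi\mid\eps_1,\ldots,\eps_k],\qquad
\lambda_k:=\frac{\ip{\Phi_{k-1}}{u_k}}{\ip{\Phi_{k-1}}w},\qquad
u_k':=\frac{u_k-\lambda_kw}4.
$$
We have $\ip{\Phi_{k-1}}w\ge1$. Hence $|\lambda_k|\le3$ and $u_k'\in B$, and
also $\ip{\Phi_{k-1}}{u_k'}=0$.

For $k=1,\ldots,N$ we show $u_k'$ to Chooser and get an answer $\eta_k$. If
$\eta_k=\eps_k$, the round stands, and otherwise we erase it from the history.
Thus $\eta_k$ is a function of $\eps_1,\ldots,\eps_{k-1}$, and the final sum
$y=\frac12\sum_k(\eta_k+\eps_k)u_k'$ has norm at most $V$. In
$\Ex\ip{\varphi+2\psi}y$ the terms with $\eta_k$ vanish, and so do the terms
$\Ex\,\eps_k\ip\psi{u_k'}$. Therefore
$$
3V\ge\Ex\ip{\varphi+2\psi}y
=\frac18\,\Ex\Bigl[\|Y\|-\ip\varphi w\sum_k\eps_k\lambda_k\Bigr]
\ge\frac{\Ex\|Y\|-3\sqrt N}8.
$$
We conclude that $M_N\le24V_N+3\sqrt N\le29V_N$.
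\proofend

\section{The Steinitz Constant}\label{s:st}

A \emph{schedule} is a continuous piecewise linear map
$x\colon[0,1]\to[0,1]^n$ whose coordinates are nondecreasing and go from $0$
to $1$. We think of it as a fractional ordering. It comes with a partition of
$[0,1]$ into \emph{slots} on which it is linear. An index $i$ is \emph{open}
in the slot $[s,t]$ if $x_i(s)<1$ and $x_i(t)>0$. The \emph{width} of the
schedule is the largest number of indices open in one slot. Subdividing slots
does not increase it.

Theorem~\ref{t:st} follows at once from the next two statements.

\begin{prop}\label{p:round}
Let $v_1,\ldots,v_n\in B$, and let $x$ be a schedule of width at most $N$.
Then the vectors have an ordering in which every partial sum is within
distance $O(M_N(B))$ of the curve $\sum_ix_i(t)v_i$.
\end{prop}

\begin{prop}\label{p:width}
If $v_1,\ldots,v_n\in B$ have zero sum, then there is a schedule of width
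$O(d\log2d)$ with $\|\sum_ix_i(t)v_i\|\le1$ for all $t$.
\end{prop}

\subsection{Rounding a Schedule}

\heading{Proof of Proposition~\ref{p:round}. }
Let $t_0<\cdots<t_m$ be the endpoints of the slots. At each $t_k$ at most $N$
coordinates are fractional. We round them one binary digit at a time, as in
\cite{LSV}. First we round all $x_i(t_k)$ down to multiples of $2^{-h}$, where
$2^h\ge N$. This moves each sum $\sum_ix_i(t_k)v_i$ by at most~$1$.

Suppose that all values are multiples of $2^{-l}$, $l\ge1$. For an index $i$
and an odd integer $q$, the $k$ with $x_i(t_k)=q2^{-l}$ form an interval. We
create a copy of $v_i$ with this lifetime. At most $N$ copies are alive at any
$k$. We sign the copies optimally and change the corresponding values by
$\pm2^{-l}$. The values become multiples of $2^{-l+1}$, they remain monotone
in $k$, and each sum moves by at most $2^{-l}\delta_N(B)$.

In the end we have sets
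$\emptyset=S_0\subseteq\cdots\subseteq S_m=\{1,\ldots,n\}$, and the sum over
$S_k$ is within $1+\delta_N(B)$ of the original point at time $t_k$. Values
$0$ and $1$ were never changed. So the members of $S_k\setminus S_{k-1}$ are
open in the $k$th slot, and there are at most $N$ of them. We order them by
independent uniform numbers $\xi_i\in[0,1]$. Symmetrization and L\'evy's
inequality give
$$
\Ex\sup_{0\le s\le1}\Bigl\|\sum_i(1_{\xi_i\le s}-s)v_i\Bigr\|
\le2\,\Ex\sup_s\Bigl\|\sum_{i:\,\xi_i\le s}\eps_iv_i\Bigr\|
\le4\,\Ex\Bigl\|\sum_i\eps_iv_i\Bigr\|\le4M_N(B),
$$
with $i$ running over $S_k\setminus S_{k-1}$. So in some order the
intermediate sums stay within $4M_N(B)$ of the segment between the sums over
$S_{k-1}$ and $S_k$. Theorem~\ref{t:ub} completes the proof.
\proofend

\subsection{A Schedule of Small Width}

Repeated halving by linear dependencies, in the manner of B\'ar\'any and
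Grinberg \cite{BG}, gives width $O(d\log n)$. To get rid of $n$, we split the
vectors into groups working at different time scales. Each group stays exact
only in a few directions, and a faster group repairs the rest of its error.

We may assume that all $v_i$ are nonzero. We set
$$
D:=\max(d,100),\qquad\eta:=2D^{-12},\qquad K:=D^9,\qquad R:=2^P,
$$
where $P$ is the integer with $D^{13}\le R<2D^{13}$. Then $P\le D$ and
$P=O(\log2d)$.

\begin{lemma}\label{l:vol}
If $Q'\subseteq Q$ are convex bodies in $\R^d$ symmetric about the origin,
then there is a linear subspace $E$ with $Q\subseteq D^2Q'+E$ and
$D^{\dim E}\le\vol Q/\vol Q'$.
\end{lemma}

\heading{Proof. }
We start with $E=\{0\}$ and $G=Q'$, and we maintain
$G\subseteq Q\cap(Q'+E)$. As long as some $y\in Q$ lies outside $D^2Q'+E$, we
add $y$ to $E$ and replace $G$ by $\conv(G\cup\{\pm y\})$. Since
$y\notin D^2G$, some linear functional $f$ has $|f|\le1$ on $G$ and
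$f(y)>D^2$. Among the sections of $G$ parallel to $\ker f$, the central one is
the largest. So the double cone over it with apexes $\pm y$ has volume at
least $(D^2/d)\vol G\ge D\vol G$.
\proofend

\heading{Layers and epochs. }
We partition the vectors into \emph{layers} $L_1,\ldots,L_r$. The layer $L_m$
is chosen among the vectors not used before, as a basis of their span with the
largest possible volume. By Cramer's rule, each of these vectors is a
combination of $L_m$ with coefficients in $[-1,1]$. Let
$$
Q_m:=\conv\{\pm v:v\in L_m\cup\cdots\cup L_r\}+\eta B.
$$
Every point of $Q_m$ is within distance $\eta$ of a combination of $L_m$ with
coefficients in $[-1,1]$. We have
$2B\supseteq Q_1\supseteq\cdots\supseteq Q_r\supseteq\eta B$, and the ratio of
the volumes of $2B$ and $\eta B$ is $D^{12d}$.

Next, we cut the sequence of layers into \emph{epochs}. An epoch $e$ beginning
with $L_a$ ends with the last $L_b$ such that $Q_a\subseteq D^2Q_b$. We write
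$Q(e):=Q_a$, and we let $\sigma_e$ be the sum of the vectors in $e$. By
Lemma~\ref{l:vol}, the volume of $Q(e)$ drops by a factor of at least $D$ from
one epoch to the next. So there are at most $12d+1\le13d$ epochs.

The \emph{level} of an epoch with $\ell$ layers is the largest integer
$g\ge0$ with $2KR^g\le\ell$, or $0$ if there is none. In both cases
$\ell<2KR^{g+1}$. The \emph{$g$-grid} divides $[0,1]$ into $R^g$ equal slots.
The next lemma says that an epoch can follow a prescribed detour.

\begin{lemma}\label{l:epoch}
Let $e$ be an epoch of level $g$. Let $h\colon[0,1]\to\frac12D^7Q(e)$ be
continuous and linear on the slots of the $g$-grid, with $h(0)=h(1)=0$. Then
the vectors of $e$ have a schedule on the $g$-grid, of width at most $3dKR$,
such that each coordinate is fractional at no more than one grid point and
$$
\Bigl\|\sum_{i\in e}x_i(t)v_i-t\sigma_e-h(t)\Bigr\|\le K\eta
\qquad\mbox{for all $t$.}
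$$
\end{lemma}

\heading{Proof. }
If $g=0$, then $h=0$ and we take $x_i(t)=t$. Otherwise, let $q:=R^g$. The sum
of each of the $\ell$ layers differs from the mean $\sigma_e/\ell\in dQ(e)$ by
an element of $2dQ(e)$. We apply the bound of Grinberg and Sevastyanov to
these differences. It orders the layers so that, for every $m$, the sum of the
first $m$ layers lies in $m\sigma_e/\ell+2d^2Q(e)$.

Let $n_k:=\lfloor k\ell/q\rfloor$, so that $2K\le n_{k+1}-n_k\le2KR+1$. At
time $k/q$, $0<k<q$, we give the value $1$ to the first $n_k-K$ layers, the
value $\frac12$ to the next $2K$ layers, and $0$ to the rest. The weighted sum
is the average of two partial sums, and it lies in $(k/q)\sigma_e+3d^2Q(e)$.
To reach $(k/q)\sigma_e+h(k/q)$, we must add a vector $y\in D^7Q(e)$.

For each layer $L_m$ of the epoch we have $y\in KQ_m$. So $y/(2K)$ is within
$\eta/2$ of a combination of $L_m$ with coefficients in $[-\frac12,\frac12]$.
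We add these coefficients to the values in the $2K$ middle layers. Different
$k$ have disjoint sets of middle layers, so all coordinates stay monotone.
Finally, we interpolate linearly. At most $2KR+2K+1\le3KR$ layers contain
indices open in a given slot.
\proofend

\heading{Proof of Proposition~\ref{p:width}. }
For $g\ge0$, let $e(g)$ be the first epoch of level at least $g$, and let
$Q^g:=Q(e(g))$. If there is no such epoch, let $Q^g:=\eta B$. The bodies $Q^g$
decrease with $g$, and $Q^g$ contains all vectors of level $g$.
Lemma~\ref{l:vol} gives subspaces $E_g$ with
$$
Q^g\subseteq D^2Q^{g+2}+E_g,\qquad\sum_gd_g\le24d,\qquad
\mbox{where }d_g:=\dim E_g,
$$
since the volume ratios telescope over even $g$ and over odd $g$. We write
each vector of level $g$ as $v_i=v_i'+v_i''$, with $v_i'\in E_g$ and
$v_i''\in D^2Q^{g+2}$.

Suppose that values $x_i\in[0,1]$ are given on some set of indices of level
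$g$. To \emph{sharpen} them, we first move to a vertex of the polytope of all
values in $[0,1]$ with the same $\sum x_i$, $\sum x_iv_i'$, and
$\sum x_iv_i''$, keeping the integral values fixed. At most $2d+1$ values
remain fractional. Then we do the same again, now preserving only $\sum x_i$
and $\sum x_iv_i'$. As a result, at most $d_g+1$ values are fractional,
$\sum x_i$ is unchanged, and $\sum x_iv_i$ has moved by an element of
$(2d+1)D^2Q^{g+2}$.

We treat the nonempty levels, of which there are at most $13d$, in increasing
order. Level $g$ will leave an error function
\begin{equation}\label{e:err}
r_g\colon[0,1]\to9D^4Q^{g+2},
\end{equation}
which is continuous, linear on the slots of the $(g+2)$-grid, and zero at $0$
and $1$. The epoch $e(g+2)$, if it exists, is in charge of canceling it.

Let us describe the treatment of level $g$. For each epoch $e$ of this level,
let $h_e$ be minus the sum of the $r_{g'}$ with $e(g'+2)=e$. All of these have
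$g'\le g-2$, so they are already known and linear on the slots of the
$g$-grid. The values of $h_e$ lie in $117D^5Q(e)\subseteq\frac12D^7Q(e)$. We
apply Lemma~\ref{l:epoch} to each such $e$ and $h_e$. Together the resulting
schedules form a schedule for level $g$, of width at most
$13d\cdot3dKR<R^2$.

Now we make this schedule narrow. First we sharpen it at every interior grid
point. This preserves monotonicity, since a coordinate that is fractional at
one grid point is $0$ at the earlier ones and $1$ at the later ones. Call an
index \emph{whole} in a slot if it goes from $0$ to $1$ within that slot. Each
slot now has fewer than $R^2=2^{2P}$ whole indices and at most $2(d_g+1)$
other open indices.

Then we bisect every slot, and at its midpoint we sharpen the values of the
whole indices, which all equal $\frac12$. Their sum is preserved. So each half
has at most half as many whole indices as the slot had, and it gains at most
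$d_g+1$ other open indices. After $2P$ rounds of bisection we are on the
$(g+2)$-grid, no whole index is left, and the width is at most
$(2P+2)(d_g+1)$.

Let $r_g(t)$ be the total change of $\sum x_i(t)v_i$ caused by the $2P+1$
rounds of sharpening. It lies in $(2P+1)(2d+1)D^2Q^{g+2}$, which gives
(\ref{e:err}).

When all levels are done, we put their schedules together on the finest grid.
The width is at most
$$
(2P+2)(24d+13d)=O(d\log2d).
$$
In the sum $\sum_ix_i(t)v_i$, the terms $t\sigma_e$ add up to zero, and the
$h_e$ cancel all the $r_g$ for which $e(g+2)$ exists. The remaining $r_g$ have
values in $9D^4\eta B$. So the norm of the sum is at most
$13d\,(K+9D^4)\,\eta\le1$.
\proofend

\section{Conclusion}

Theorems~\ref{t:ub} and~\ref{t:lb} settle the problem with lifetimes up to
constant factors. The application to the Steinitz lemma is not sharp, and we
have not proved the conjectured bound $O(\sqrt d)$ for the cube. One factor of
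$\sqrt{\log d}$ is lost in Proposition~\ref{p:width}. If the width there can
be reduced to $O(d)$, then $S(B)=O(M_d(B))$ for every norm, which would
include the Euclidean Steinitz bound of \cite{OAI}. The other factor is
inherent in the use of arbitrary lifetimes, since $\delta_d([-1,1]^d)$ has
order $\sqrt{d\log d}$ by Theorem~\ref{t:lb}.

Our argument also uses the freedom to reorder the vectors, and it gives no
bound for signed partial sums in a prescribed order. Finally, the proof of
Theorem~\ref{t:ub} goes through a game of exponential size. We do not know
whether signs of the same quality can be found in polynomial time.

\end{document}
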